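\documentclass[reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\MS}{\mathscr H}
\newcommand{\Pos}{\mathcal P}
\newcommand{\Av}{\mathcal M}
\newcommand{\Nb}{\mathcal N}
\newcommand{\id}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\title[Minimal graphs over analytic domains]{Sharp boundary regularity for minimal graphs\\ over analytic domains in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider generalized (BV) solutions $v$ of the Dirichlet problem for the minimal surface equation over a bounded real-analytic domain $\Omega\subset\R^n$, with a $C^{1,\alpha}$ datum. We prove that the trace of $v$ is locally Lipschitz outside a compact set of dimension at most $n-3$ which depends only on $\Omega$, and we find the optimal H\"older exponent of $v$ outside this set. We also prove that $v$ is H\"older continuous near every boundary point at which the mean curvature of $\partial\Omega$ does not change sign.

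Both statements are sharp. For every $n\ge3$ there are analytic data whose trace is discontinuous along an $(n-3)$-dimensional submanifold. Where the mean curvature is nonpositive, the H\"older exponent of the trace can be arbitrarily small already for $n=3$. Thus the Lipschitz theorem of De Lellis, De Philippis and Figalli holds without exceptional points only in the plane.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain with smooth boundary, and let $g\in C^{1,\alpha}(\partial\Omega)$ with $\alpha\in(0,1)$. Among the graphs over $\Omega$ with boundary values $g$ there need not be one of least area. One therefore minimizes the relaxed functional
\[
\int_\Omega\sqrt{1+|Dv|^2}+\int_{\partial\Omega}|v-g|\,d\mathcal H^{n-1},\qquad v\in BV(\Omega).
\]
A minimizer $v$ exists, is bounded, and is a smooth solution of the minimal surface equation in $\Omega$, cf.~\cite[Chapter~14]{Giusti}. We call it the generalized solution. Its trace $h$ may differ from $g$.

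The graph of $v$ and the portion of $\partial\Omega\times\R$ between the graphs of $g$ and $h$ form an integral current. This current has least mass among those supported in $\overline\Omega\times\R$ with the same boundary, cf.~\cite{LauLin} and \cite[Section~1]{Bourni}. Its support $G$ is always regular.

\begin{thm}[Simon \cite{Simon76}, Bourni \cite{Bourni}]\label{t:Bourni}
$G$ is a compact embedded $C^{1,\alpha}$ hypersurface with boundary in $\R^{n+1}$, and $\partial G$ is the graph of $g$.
\end{thm}

Since $G$ can be vertical, this does not even give the continuity of $v$ up to $\partial\Omega$. That question depends on the mean curvature $H$ of $\partial\Omega$ (the sum of the principal curvatures, positive for a ball). On open sets where $H\ge0$ the datum is attained continuously \cite[Theorem~15.9]{Giusti}. Where $H<0$, Simon \cite{Simon76} proved that $h$ is locally Lipschitz and $v$ is H\"older continuous, and Lau and Lin \cite{LauLin} showed that the best exponent is $1/2$; see also \cite{Lin,EL}.

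The difficulty lies at the zeros of $H$. Simon \cite{Simon82} gave a sufficient condition for continuity at such a point, but also examples of discontinuous solutions, and Williams \cite{Williams} gave examples with $C^\infty$ boundary. Recently De Lellis, De Philippis and Figalli \cite{DDF} showed that analyticity removes this pathology in the plane.

\begin{thm}[De Lellis--De Philippis--Figalli \cite{DDF}]\label{t:DDF}
If $n=2$ and both $\partial\Omega$ and $g$ are real analytic, then $h$ is Lipschitz.
\end{thm}

Their proof rests on the explicit classification of the homogeneous solutions of a degenerate obstacle problem in two variables. It also gives finer information, such as one-sided derivatives of $h$, which we do not discuss.

Here we determine what remains of Theorem~\ref{t:DDF} in arbitrary dimension. Let $k(p)\ge0$ be the vanishing order of $H$ at $p\in\partial\Omega$. We call $p$ \emph{ordinary} if, near $p$,
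\[
H=a\,\sigma^{k(p)}\qquad\text{with $a,\sigma$ smooth,}\quad a(p)\ne0,\quad \sigma(p)=0,\quad d\sigma(p)\ne0 .
\]
This includes all points where $H\neq0$. Let $S\subset\{H=0\}$ be the compact set of points which are not ordinary.

\begin{thm}\label{t:main}
Let $\Omega\subset\R^n$, $n\ge 2$, be a bounded domain with real-analytic boundary, let $g\in C^{1,\alpha}(\partial\Omega)$, and let $v$ and $h$ be as above. Then $k$ is finite everywhere, and:
\begin{enumerate}
\item[(i)] $S$ is contained in finitely many analytic submanifolds of dimension at most $n-3$. It is empty if $n=2$ and finite if $n=3$.
\item[(ii)] Near every $p\in\partial\Omega\setminus S$ the trace $h$ is Lipschitz, and $v$ is H\"older continuous up to the boundary with exponent $1/(k(p)+2)$.
\item[(iii)] If $H$ does not change sign in a neighborhood of $p\in\partial\Omega$, then near $p$ the function $v$ is H\"older continuous up to the boundary, with an exponent depending only on $n$ and $k(p)$.
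\end{enumerate}
\end{thm}

In particular $v$ is H\"older continuous up to any component of $\partial\Omega$ on which $H\le0$. The next result shows that the dimension $n-3$ cannot be lowered, that the sign condition in (iii) cannot be dropped, and that the exponent of $h$ in (iii) must depend on $k(p)$.

\begin{thm}\label{t:examples}
\leavevmode
\begin{enumerate}
\item[(i)] For every $n\ge3$ there are a bounded domain $\Omega\subset\R^n$ with real-analytic boundary and a quadratic polynomial $g$ such that $\operatorname{ess\,lim\,inf}h<\operatorname{ess\,lim\,sup}h$ at every point of a nonempty $(n-3)$-dimensional submanifold of $\partial\Omega$.
\item[(ii)] For every $\vartheta\in(0,1)$ there are a bounded domain $\Omega\subset\R^3$ with real-analytic boundary, a polynomial $g$, and a point $p\in\partial\Omega$ such that $H\le0$ near $p$ and $h$ is not of class $C^{0,\vartheta}$ in any neighborhood of $p$.
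\end{enumerate}
\end{thm}

\begin{remark}[Smooth domains]
Analyticity is used only to show that $k$ is finite and to prove (i) in Theorem~\ref{t:main}. For a $C^\infty$ boundary, (ii) holds at every ordinary point and (iii) holds whenever $k(p)<\infty$. For instance, if $0$ is a regular value of $H$, then $h$ is Lipschitz and $v\in C^{0,1/3}(\overline\Omega)$. Note also that, by (i) and (ii), Theorem~\ref{t:DDF} remains true for $g\in C^{1,\alpha}$. The exponent in (ii) is optimal at every point where the datum is not attained, cf.~Remark~\ref{r:exponent}.
\end{remark}

\begin{remark}[Why the plane is special]
Suppose that the complement of $\Omega$ lies locally on one side of its tangent plane at $p$, and touches it only at $p$. For an analytic curve this forces $H\le0$ near $p$. For an analytic surface it does not, because a positive quartic form in two variables need not be subharmonic. In our example the tangent plane prevents a suitable datum from being attained at $p$, while the datum is attained on the set $\{H>0\}$, which accumulates at $p$.
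\end{remark}

\begin{remark}[Method]
Following \cite{LauLin,Lin,DDF}, we write $G$ as a graph over the cylinder $\partial\Omega\times\R$. The gap $u(x,t)$ between the two then solves a quasilinear version of
\[
\Delta u=-H(x)\id_{\{u>0\}},\qquad u\ge0,\qquad u_t\ge0,
\]
and the regularity of $v$ amounts to lower bounds for $u_t$. Obstacle problems with a degenerate right-hand side have been studied for model cases in \cite{Yer15,Yer16,Liu}. For a general $H$ we cannot list the homogeneous solutions, and we use no monotonicity formula. Instead, we attach to each point of $\{u>0\}$ a ball on which $u$ is comparable to a constant. If $H\le0$ vanishes to finite order, the average of $u$ over the boundary of this ball exceeds its value at the center by a definite factor. Hence $u^{1-\vartheta}$ is subharmonic \emph{on average}, although it need not be so pointwise, and this is enough to place it below a multiple of $u_t$.
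\end{remark}

Section~\ref{s:obstacle} sets up the obstacle problem. Section~\ref{s:blowup} introduces the balls just mentioned, and Section~\ref{s:max} proves the corresponding maximum principle and the H\"older estimate. The Lipschitz estimate is obtained in Section~\ref{s:ordinary}, and Theorem~\ref{t:main} is deduced in Section~\ref{s:proof}. The two examples occupy Sections~\ref{s:disc} and~\ref{s:holder}.

\section{Generalized graphs and the obstacle problem}\label{s:obstacle}

We write $\mathbf n(\xi):=\xi/\sqrt{1+|\xi|^2}$ and $\MS w:=\dv\mathbf n(\nabla w)$. Points of $\R^n$ are denoted by $(x,z)\in\R^{n-1}\times\R$, and $t$ is the last coordinate of $\R^{n+1}$. We shall use three consequences of Theorem~\ref{t:Bourni}.
\begin{itemize}
\item[(G1)] At a point of $G\setminus\partial G$ lying over $\partial\Omega$, the hypersurface $G$ is tangent to $\partial\Omega\times\R$, because it lies on one side of it.
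\item[(G2)] Suppose that near a point of $G\setminus\partial G$ we have $G=\{z=w(x,t)\}$, and that small displacements in the positive $z$ direction remain in $\overline\Omega\times\R$. Then $\MS w\le0$ weakly, by minimality.
\item[(G3)] If $\phi$ is smooth on an open subset of $\R^n$ and $\MS \phi<0$, then $t-\phi(x,z)$ has no local maximum on $G\setminus\partial G$. Over $\partial\Omega$ this follows from (G1), and over $\Omega$ from $\MS v=0$.
\end{itemize}

Fix $p\in\partial\Omega$. Choose coordinates in which $p=0$ and, locally, $\Omega=\{z>\varphi(x)\}$ with $\varphi(0)=|\nabla\varphi(0)|=0$. We regard $g$, $h$ and $H=\MS\varphi$ as functions of $x$, and we set
\[
f:=-H,\qquad y:=(x,t)\in\R^n .
\]
The next lemma is the $n$-dimensional form of the reduction in \cite[Section~3]{DDF}.

\begin{lem}\label{l:chart}
Either $\nabla v$ is bounded near $p$, or the following holds after possibly replacing $(v,g)$ by $(-v,-g)$. There are $T\ge g(0)$, $\rho_0>0$, and a nonnegative $u\in C^{1,\alpha}(\Lambda)$, where
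\[
\Lambda:=\{|x|<\rho_0,\ g(x)\le t<T+\rho_0\},
\]
such that:
\begin{enumerate}
\item the graph $\{z=\varphi(x)+u(x,t)\}$ is contained in $G$, and it contains the part of $G$ lying over a neighborhood of $p$;
\item $u=0$ on $\{t=g(x)\}$, and $u=|\nabla u|=0$ on $F:=\{0\}\times[g(0),T]$;
\item $u_t>0$ on $\Pos:=\{u>0\}$;
\item the limit $h(x)=\lim_{s\downarrow0}v(x,\varphi(x)+s)$ exists for all $|x|<\rho_0$, $h(0)=T$, and $\Pos=\Lambda\cap\{t>h(x)\}$.
\end{enumerate}
\end{lem}

\begin{proof}
The cluster values of $v$ at $p$ form a compact interval $[t_-,t_+]$. Near $p$, the trace takes its values in an arbitrarily small neighborhood of this interval. Hence the fiber $\{t:(p,t)\in G\}$ is the convex hull of $[t_-,t_+]\cup\{g(0)\}$.

The tangent cone of $G$ at $(p,g(0))$ is a half-hyperplane, and its boundary does not contain the vertical vector $e_{n+1}$. If it contains neither of $\pm e_{n+1}$, then the fiber is a point and $\nabla v$ is bounded near $p$. Otherwise it contains exactly one of them, which we may assume to be $e_{n+1}$, and the fiber is an interval $[g(0),T]$. By (G1), $G$ is tangent to $\{z=0\}$ along the whole fiber. The projection $(x,z,t)\mapsto(x,t)$ is injective on the fiber, so it maps a neighborhood of the fiber in $G$ diffeomorphically onto a neighborhood of $F$ in $\{t\ge g(x)\}$. This gives (1) and (2).

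In $\Pos$ we have $v(x,\varphi(x)+u(x,t))=t$, so $u_t\neq0$. For fixed $x$, the function $u(x,\cdot)$ vanishes at the lower endpoint of each interval of positivity. Therefore $u_t>0$ in $\Pos$, and there is at most one such interval. There is exactly one if $|x|$ is small, since $u(0,t)>0$ for $t>T$. Shrinking the range of $x$ in the definition of $\Lambda$, we obtain (4).
\end{proof}

Until the end of Section~\ref{s:ordinary} we assume the second alternative. By (G2), $\MS(\varphi+u)\le0$ in the interior of $\Lambda$, with equality in $\Pos$. So $\varphi+u$ solves an obstacle problem with the smooth obstacle $\varphi$. It follows that $u\in W^{2,2}_{\rm loc}$, cf.~\cite[Chapter~IV]{KS}, and that $D^2u=0$ a.e.\ on $\{u=0\}$. Set
\[
\bar A:=\int_0^1D\mathbf n(\nabla\varphi+s\nabla u)\,ds,\qquad A:=D\mathbf n(\nabla\varphi+\nabla u),\qquad L:=\dv(A\nabla\,\cdot\,).
\]
These matrices are uniformly elliptic, H\"older continuous, and equal to the identity on $F$. We have
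\begin{equation}\label{e:pde}
\dv(\bar A\nabla u)=f\id_{\Pos}\le f\quad\text{in the interior of }\Lambda,\qquad Lu_t=0\quad\text{in }\Pos .
\end{equation}
In $\Pos$ the first equation can also be written as $A:D^2u=f+b\cdot\nabla u$, with $b$ H\"older continuous.

\section{Blow-ups at the intrinsic scale}\label{s:blowup}

From now on we assume that $f$ has finite vanishing order $k$ at $0$. Let $\Nb_\rho:=\{y\in\Lambda:\dist(y,F)\le\rho\}$, which is compact for small $\rho$. A statement holds \emph{near $F$} if it holds in $\Pos\cap\Nb_\rho$ for some $\rho>0$. Unless otherwise stated, constants may depend on $u$, $\varphi$ and $g$.

Define
\[
\omega(y,r):=\sum_{i=0}^k|D^if(x)|\,r^i .
\]
For $x$ small we have $\omega(y,r)\ge cr^k$. Let $\mathscr P$ be the compact set of polynomials $P$ on $\R^n$ of degree at most $k$ with $\sum_i|D^iP(0)|=1$. By Taylor's formula,
\begin{equation}\label{e:taylor}
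\frac{f(y+r\,\cdot)}{\omega(y,r)}=P_{y,r}+O(r)\quad\text{in }C^1_{\rm loc}(\R^n),\qquad P_{y,r}\in\mathscr P .
\end{equation}
For $y\in\Pos$ we define the \emph{intrinsic scale} $r=r(y)>0$ by
\[
u(y)=r^2\,\omega(y,r).
\]
Near $F$ it satisfies
\begin{equation}\label{e:scale}
cr^{k+2}\le u\le Cr^2 .
\end{equation}
In particular $r(y)\to0$ as $y$ approaches $F$. Finally, set $\delta(y):=t-g(x)$.

We first treat the points whose distance from the fixed boundary is at most a multiple of their scale. There all the estimates we need follow from Harnack's inequality.

\begin{lem}\label{l:boundary}
For every $R\ge1$ there is $C_R$ such that, near $F$,
\[
|\nabla u|+\frac ur\le C_R\,u_t\qquad\text{on }\{\delta\le Rr\}.
\]
\end{lem}

\begin{proof}
Fix such a point $y=(x,t)$ and write $\delta=\delta(y)$. By \eqref{e:taylor},
\[
\delta^2\sup_{B_\delta(y)}|f|\le C\delta^2\omega(y,\delta)\le CR^{k+2}u(y).
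\]
Choose $c_1\le1/4$, depending on the Lipschitz constant of $g$, so that $B_{4c_1\delta}(y)\subset\Lambda$. Harnack's inequality gives $u\le Cu(y)$ in $B_{2c_1\delta}(y)$. Since $u_t\ge0$, the same bound holds in
\[
\{(x',t'):|x'-x|<c_1\delta,\ g(x')<t'<t+c_1\delta\}.
\]
As $u$ vanishes on the bottom of this set, the boundary gradient estimate \cite[Corollary~8.36]{GT} gives $|\nabla u|\le Cu(y)/\delta$ in the analogous set with $c_1/2$ in place of $c_1$.

Let $s\in(g(x),t)$ satisfy $u(x,s)=u(y)/2$. By the gradient bound, the $c\delta$-neighborhood of the segment $\{x\}\times[s,t]$ lies in $\Pos$. The segment has length less than $\delta$, so $u_t\ge u(y)/(2\delta)$ at one of its points. Applying Harnack's inequality to $u_t$ along the segment, we find $u_t(y)\ge cu(y)/\delta$. This bounds both $|\nabla u(y)|$ and $u(y)/r\le Ru(y)/\delta$.
\end{proof}

\begin{defn}
A sequence $y_j\in\Pos$ with $\dist(y_j,F)\to0$ is \emph{interior} if $(\delta/r)(y_j)\to\infty$. It is \emph{degenerate} if $(ru_t/u)(y_j)\to0$.
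\end{defn}

By Lemma~\ref{l:boundary}, every degenerate sequence is interior.

\begin{lem}\label{l:blowup}
Let $y_j$ be an interior sequence and $r_j:=r(y_j)$. Up to a subsequence, $P_{y_j,r_j}\to P\in\mathscr P$, and
\[
u_j(\xi):=\frac{u(y_j+r_j\xi)}{u(y_j)}
\]
converges in $C^1_{\rm loc}(\R^n)$ and in $C^2_{\rm loc}(\{U>0\})$ to a function $U\ge0$ with
\[
U(0)=1,\qquad U_t\ge0,\qquad |\Delta U|\le|P|\ \text{ in }\R^n,\qquad \Delta U=P\ \text{ in }\{U>0\}.
\]
Moreover:
\begin{enumerate}
\item[(a)] $P$ is positive somewhere, and it is not an odd power of a nonconstant affine function;
\item[(b)] if $y_j$ is degenerate, then $U_t=0$ in the component $\mathcal O$ of $\{U>0\}$ containing $0$.
\end{enumerate}
\end{lem}

\begin{proof}
The domains of the $u_j$ exhaust $\R^n$. The $u_j$ solve \eqref{e:pde} with coefficients converging to the identity, and with $f$ replaced by the left-hand side of \eqref{e:taylor}. Since $u_j\ge0$ and $u_j(0)=1$, Harnack's inequality and the Schauder estimates give the convergence and the displayed properties. We also obtain $\Delta U\le P$ in $\R^n$.

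Suppose that (a) fails. Then there is a point about which the spherical means of $P$ are nonpositive and not identically zero: any point if $P\le0$, and any point where $P<0$ if $P$ is an odd power. These means are polynomial in the radius, so they are less than a negative constant for large radii. Since $\Delta U\le P$, the spherical means of $U$ tend to $-\infty$, contradicting $U\ge0$.

In case (b) the nonnegative function $U_t$ is harmonic in $\mathcal O$ and vanishes at $0$.
\end{proof}

Let $c_*\in(0,1/2)$ be a constant to be fixed in the next proof, and put $B_y:=B_{c_*r(y)}(y)$. If $\overline{B_y}\subset\Pos$ and $w$ is continuous, we denote by $\Av_yw$ the value at $y$ of the $L$-harmonic function in $B_y$ which agrees with $w$ on $\partial B_y$. Thus $\Av_y$ is integration against a probability measure on $\partial B_y$, and
\begin{equation}\label{e:average}
\Av_yu_t=u_t(y),\qquad |\Av_yw-w(y)|\le Cr(y)^2\sup_{B_y}|Lw|\quad\text{for }w\in C^2(\overline{B_y}).
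\end{equation}

\begin{lem}\label{l:gain}
There are positive constants $c_*,c_0,C_0$, depending only on $n$ and $k$, such that along every interior sequence the following hold at $y=y_j$ for all large $j$, with $r=r(y)$.
\begin{enumerate}
\item[(a)] On $\overline{B_y}$ we have $\frac12u(y)\le u\le2u(y)$ and $r|\nabla u|+r^2|D^2u|\le C_0u(y)$. In particular $|\nabla A|\le C$ there.
\item[(b)] If $f\ge0$ on $B_y$, then $\Av_yu\ge(1+2c_0)u(y)$.
\item[(c)] For every smooth vector field $X=\sum_{i<n}X^i(x)\partial_{x_i}$,
\[
|\Av_y(Xu)-Xu(y)|\le C\Big(r^2\sup_{B_y}|Xf|+u(y)\Big),
\]
where $C$ depends on $X$ but not on the sequence.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to argue along subsequences as in Lemma~\ref{l:blowup}. By Harnack's inequality, every limit satisfies $|\nabla U|\le C(n,k)$ in $B_1$. We choose $c_*$ so that $|U-1|\le1/4$ in $B_{2c_*}$. Then $|D^2U|\le C(n,k)$ on $\overline{B_{c_*}}$, and (a) follows. For its last assertion we use \eqref{e:scale}.

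Let $\bar U$ be the harmonic function in $B_{c_*}$ which agrees with $U$ on the boundary. By (a), the rescaled coefficients of $L$ converge to the identity in $C^1(\overline{B_{c_*}})$. Hence
\[
\frac{\Av_{y_j}u}{u(y_j)}\longrightarrow\bar U(0)=1+\int_{B_{c_*}}\mathcal G\,P,
\]
where $\mathcal G>0$ is the Green function with pole at $0$. The last integral has a positive minimum $3c_0$ on the compact set of those $P\in\mathscr P$ which are nonnegative on $B_{c_*}$. This proves (b).

Differentiating the equation in $\Pos$ gives
\[
L(\partial_iu)=\partial_if-\dv\big[(A-D\mathbf n(\nabla\varphi))\nabla\partial_i\varphi\big].
\]
The expression in square brackets is a smooth function of $(x,\nabla u)$ which vanishes when $\nabla u=0$. Since $|\nabla A|\le C$, we conclude that $|L(Xu)-Xf|\le C(|\nabla u|+|D^2u|)$ on $B_y$. Now (c) follows from (a) and \eqref{e:average}.
\end{proof}

As a first consequence,
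\begin{equation}\label{e:gradient}
|\nabla u|\le C\Big(u_t+\frac ur\Big)\qquad\text{near }F.
\end{equation}
Indeed, a sequence approaching $F$ along which $|\nabla u|>j(u_t+u/r)$ would be interior by Lemma~\ref{l:boundary}, and it would contradict Lemma~\ref{l:gain}(a).

\section{A maximum principle for averages}\label{s:max}

The next lemma is modeled on the classical proof of directional monotonicity in the obstacle problem, cf.~\cite{Simon76,Caffarelli}. The pointwise differential inequality used there is replaced by an inequality for $\Av_y$, and the usual quadratic cut-off by one which vanishes to high order.

\begin{lem}\label{l:max}
Let $w$ be continuous and satisfy $w\le C(u_t+u/r)$ near $F$. Assume that along every degenerate sequence
\begin{equation}\label{e:sub}
\Av_yw\ge w(y)+u(y)
\end{equation}
at $y=y_j$ for all large $j$. Then $w\le C'u_t$ near $F$, for some constant $C'$.
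\end{lem}

\begin{proof}
Arguing by contradiction, we find $\rho>0$ such that \eqref{e:sub} and the conclusion of Lemma~\ref{l:gain}(a) hold at every $y\in\Pos\cap\Nb_{3\rho}$ with $ru_t/u\le\rho$. Let $\eta$ be smooth, with $0\le\eta\le1$, $\eta=0$ on $\Nb_\rho$, and $\eta=1$ on $\Lambda\setminus\Nb_{2\rho}$. Set $N:=4(k+1)$ and
\[
w_j:=w-ju_t-\eta^N .
\]
It suffices to show that $w_j\le0$ in $\Pos\cap\Nb_{3\rho}$ for some $j$. Suppose not.

For large $j$ we have $w_j\le Cu/r$, and by \eqref{e:scale} this tends to $0$ with $u$. So $w_j$ attains a positive maximum at some $y_j\in\Pos\cap\Nb_{3\rho}$. At this point
\begin{equation}\label{e:atmax}
(j-C)u_t+\eta^N\le C\frac ur .
\end{equation}
Hence $ru_t/u\to0$ and $u_t\to0$ along $y_j$. Since $u_t$ is positive and continuous in $\Pos$, it follows that $u(y_j)\to0$ and $r(y_j)\to0$. By \eqref{e:atmax} we then have $\eta(y_j)\to0$, so $\overline{B_{y_j}}\subset\Pos\cap\Nb_{3\rho}$ for large $j$.

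Write $y=y_j$, $r=r(y)$ and $q=u(y)/r$. By \eqref{e:scale}, $q\ge cr^{k+1}$. Together with \eqref{e:atmax}, this gives $\eta\le\eta(y)+Cr\le Cq^{1/N}$ on $B_y$. Therefore, by \eqref{e:average},
\[
|\Av_y\eta^N-\eta^N(y)|\le Cr^2q^{1-2/N}=Cu(y)\,r\,q^{-2/N}\le Cu(y)\sqrt r .
\]
Since $y$ is a maximum point of $w_j$ and $\Av_yu_t=u_t(y)$, we obtain
\[
0\ge\Av_yw_j-w_j(y)\ge u(y)\big(1-C\sqrt r\big).
\]
This is false for large $j$.
\end{proof}

We can now prove the H\"older estimate. The same argument controls the derivatives of $u$ along the vector fields which are logarithmic for $f$.

\begin{prop}\label{p:holder}
Assume that $f\ge0$ near $0$. There is $\vartheta=\vartheta(n,k)\in(0,1)$ such that, for every smooth vector field $X=\sum_{i<n}X^i(x)\partial_{x_i}$ with $|Xf|\le Cf$,
\[
u^{1-\vartheta}+|Xu|\le Cu_t\qquad\text{near }F .
\]
\end{prop}

\begin{proof}
Choose $0<\vartheta\le1/(k+2)$ with $2^{-\vartheta}(1+2c_0)\ge1+c_0$, and let $w:=u^{1-\vartheta}\pm Xu$. By \eqref{e:scale} and \eqref{e:gradient}, $w\le C(u_t+u/r)$.

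Let $y=y_j$ belong to a degenerate sequence, with $j$ large. By Lemma~\ref{l:gain}(a), $u^{1-\vartheta}\ge(2u(y))^{-\vartheta}u$ on $\overline{B_y}$. Hence Lemma~\ref{l:gain}(b) gives $\Av_yu^{1-\vartheta}\ge(1+c_0)u(y)^{1-\vartheta}$. Moreover $r^2\sup_{B_y}|Xf|\le Cr^2\omega(y,r)=Cu(y)$. By Lemma~\ref{l:gain}(c),
\[
\Av_yw-w(y)\ge c_0u(y)^{1-\vartheta}-Cu(y)\ge u(y)
\]
for large $j$, and Lemma~\ref{l:max} applies.
\end{proof}

\section{The Lipschitz estimate at ordinary points}\label{s:ordinary}

In this section $p$ is ordinary. After rotating the $x$ variables and multiplying $\sigma$ by a constant, we have
\[
f=a\sigma^k,\qquad a(0)\ne0,\qquad\sigma(0)=0,\qquad\nabla\sigma(0)=e_1 .
\]
Set $\ell:=u^{1/(k+2)}$. Since $\omega(y,r)$ is comparable to $(|\sigma|+r)^k$, near $F$ we have
\begin{equation}\label{e:ell}
c\,r^2(|\sigma|+r)^k\le\ell^{k+2}\le C\,r^2(|\sigma|+r)^k,\qquad r\le C\ell .
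\end{equation}

We first show that degenerate sequences stay far from $\{f=0\}$, measured at their own scale. The reason is that a blow-up would otherwise be one-dimensional and positive on a half-space. There $u_t$ can grow at most linearly, while the natural growth rate of $\nabla u$ is $k+1$. A comparison of these two rates is also used in \cite[Section~5]{DDF}.

\begin{lem}\label{l:core}
Let $k\ge1$. Along every degenerate sequence $|\sigma|/r\to\infty$, and $f>0$ on $B_{y_j}$ for large $j$.
\end{lem}

\begin{proof}
If $|\sigma|/r\to\infty$, then $P=\pm1$ in Lemma~\ref{l:blowup}, and the minus sign is excluded by part (a) of that lemma. So it suffices to prove the first assertion. Suppose that $|\sigma|/r$ is bounded along some degenerate sequence.

\smallskip\noindent\emph{Step 1: tangential derivatives.}
Along a subsequence $P=c(\xi_1+b)^k$, where $c$ has the sign of $a(0)$. By Lemma~\ref{l:blowup}(a), $k$ is even and $a(0)>0$. Thus $f\ge0$ near $0$. The vector fields
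\[
X_i:=\partial_i-\frac{\partial_i\sigma}{\partial_1\sigma}\,\partial_1,\qquad 2\le i\le n-1,
\]
annihilate $\sigma$, so Proposition~\ref{p:holder} gives
\begin{equation}\label{e:tangential}
|X_iu|\le Cu_t\qquad\text{near }F.
\end{equation}

Define $a_0>0$ by $(k+1)(k+2)a_0^{k+2}=a(0)$. Fix $K>2/a_0$ so large that our sequence eventually lies in
\[
\mathcal C:=\{y\in\Pos:|\sigma|\le K\ell\}.
\]
By \eqref{e:ell}, $r$ and $\ell$ are comparable in $\mathcal C$. Hence $q:=u_t/\ell^{k+1}$ is comparable to $ru_t/u$ there. We shall reach a contradiction by proving that $q$ has a positive lower bound in $\mathcal C$ near $F$.

\smallskip\noindent\emph{Step 2: passing to a larger scale.}
We claim that there are $R\geq 1$ and $\rho>0$ with the following property. If $y\in\mathcal C\cap\Nb_\rho$ and $q(y)\le\rho$, then one of the two points $y'=y\pm R\ell(y)e_1$ satisfies
\begin{equation}\label{e:successor}
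y'\in\mathcal C,\qquad\ell(y')\ge2\ell(y),\qquad q(y')\le q(y).
\end{equation}
It is enough to find $R$ such that every degenerate sequence $y_j\in\mathcal C$ has a subsequence along which \eqref{e:successor} holds. All constants in this step are independent of the sequence.

Put $\ell_j:=\ell(y_j)$. By Lemma~\ref{l:blowup}, along a subsequence $\ell_j^{-k-2}u(y_j+\ell_j\,\cdot)$ converges to a function $V$ with $V(0)=1$ and $|\nabla V|\le C$ in $B_1$. In the component of $\{V>0\}$ containing $0$ we have $V_t=0$, and then also $\partial_iV=0$ for $2\le i\le n-1$ by \eqref{e:tangential}. This component is therefore of the form $I\times\R^{n-1}$, with $I$ an open interval. On it $V=V(\xi_1)$ and
\[
V''=a(0)(\xi_1+b)^k,\qquad b:=\lim_j\sigma(y_j)/\ell_j\in[-K,K].
\]
We treat the case $V'(0)\ge0$ and set $y_j':=y_j+R\ell_je_1$; the other case is symmetric. Since $V$ is convex in $I$, we have $I\supset(-c_2,\infty)$ for a constant $c_2>0$, and
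\[
V(R)=(a_0R)^{k+2}\big(1+O(1/R)\big).
\]

By Harnack's inequality, a subsequence of $u_t(y_j+\ell_j\,\cdot)/u_t(y_j)$ converges locally uniformly in $\{\xi_1>-c_2\}$ to a positive harmonic function $\chi$ with $\chi(0)=1$. The Poisson representation in a half-space shows that $\chi(se_1)/(s+c_2)$ is nonincreasing in $s$. So $\chi(Re_1)\le1+R/c_2$. As $j\to\infty$ we conclude that
\begin{gather*}
\frac{\ell(y_j')}{\ell_j}\to V(R)^{\frac1{k+2}}=a_0R+O(1),\qquad
\frac{|\sigma(y_j')|}{\ell(y_j')}\to\frac{|R+b|}{V(R)^{\frac1{k+2}}}=\frac1{a_0}+O(1/R),\\
\frac{q(y_j')}{q(y_j)}\to\frac{\chi(Re_1)}{V(R)^{\frac{k+1}{k+2}}}=O(R^{-k}).
\end{gather*}
The claim follows by taking $R$ large.

\smallskip\noindent\emph{Step 3: iteration.}
Let $y\in\mathcal C\cap\Nb_{\rho/2}$ with $q(y)\le\rho$, and iterate the map $y\mapsto y'$ as long as the point remains in $\Nb_\rho$. Since $\ell$ at least doubles at each step, the chain leaves $\Nb_\rho$. Let $y_*$ be its last point in $\Nb_\rho$. The length of the chain, including the step out of $\Nb_\rho$, is at most $2R\ell(y_*)$. Hence $\ell(y_*)\ge\rho/(4R)$. Thus $y_*$ belongs to a fixed compact subset of $\Pos$, on which $q\ge c>0$. We conclude that $q(y)\ge q(y_*)\ge c$, which is the desired lower bound.
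\end{proof}

\begin{prop}\label{p:lipschitz}
If $p$ is ordinary, then
\[
|\nabla u|+u^{\frac{k+1}{k+2}}\le Cu_t\qquad\text{near }F.
\]
\end{prop}

\begin{proof}
We first show that $|\nabla u|\le Cu_t$. If $k=0$ and $f(0)>0$, this is contained in Proposition~\ref{p:holder}. If $k=0$ and $f(0)<0$, there are no degenerate sequences by Lemma~\ref{l:blowup}(a), and the bound follows from \eqref{e:gradient}.

If $k\ge1$ we apply Lemma~\ref{l:max} to
\[
w:=\frac{K'u}{|\sigma|+\ell}\pm\partial_iu,\qquad 1\le i\le n-1 ,
\]
with $K'$ large. The bound $w\le C(u_t+u/r)$ follows from \eqref{e:gradient} and \eqref{e:ell}. Let $y=y_j$ belong to a degenerate sequence. By Lemma~\ref{l:core} and \eqref{e:ell}, both $r(y)$ and $\ell(y)$ are $o(|\sigma(y)|)$. Hence $|\sigma|+\ell=(1+o(1))|\sigma(y)|$ on $\overline{B_y}$, and
\[
r^2\sup_{B_y}|\partial_if|\le Cr^2|\sigma(y)|^{k-1}\le C\frac{u(y)}{|\sigma(y)|}.
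\]
Since $f>0$ on $B_y$, Lemma~\ref{l:gain} gives, for large $j$,
\[
\Av_yw-w(y)\ge(K'c_0-C)\frac{u(y)}{|\sigma(y)|},
\]
with $C$ independent of $K'$ and of the sequence. For $K'$ large this implies \eqref{e:sub}. So $|\nabla u|\le Cu_t$ near $F$.

It follows that there are no degenerate sequences. Indeed, by Lemma~\ref{l:blowup}(b) the limit $U$ would be constant in $\mathcal O$, whereas $\Delta U=P\not\equiv0$ there. Hence $u/r\le Cu_t$ near $F$. Since $r\le C\ell$, this completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
A compact hypersurface of $\R^n$ cannot be minimal. So the analytic function $H$ does not vanish identically on any component of $\partial\Omega$, and $k$ is finite. Being upper semicontinuous, $k$ is bounded.

The sets $\{k\ge j\}$ are compact and analytic. By \L ojasiewicz's stratification theorem, cf.~\cite[Section~2]{BM}, $\partial\Omega$ is a finite union of connected analytic submanifolds on each of which $k$ is constant. On those of dimension $n-1$ we have $k=0$. A submanifold of dimension $n-2$ is locally the zero set of an analytic function $\sigma$ with $d\sigma\ne0$. If $H$ has order exactly $k$ at all its points, then $H/\sigma^k$ is analytic and does not vanish on it. So all its points are ordinary. This proves (i).

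To prove (ii) and (iii) we may assume the second alternative of Lemma~\ref{l:chart}, since in the first one $v$ is Lipschitz near $p$. Set $\tilde v(x,s):=v(x,\varphi(x)+s)$ for small $x$ and small $s>0$. The point $y=(x,\tilde v(x,s))$ belongs to $\Pos$, satisfies $u(y)=s$, and approaches $F$ as $(x,s)\to0$. Differentiating $u(y)=s$ we get
\begin{equation}\label{e:inverse}
\partial_s\tilde v=\frac1{u_t(y)},\qquad\nabla_x\tilde v=-\frac{\nabla_xu(y)}{u_t(y)}.
\end{equation}
Thus a bound $u^{1-\vartheta}\le Cu_t$ near $F$ yields $|\nabla\tilde v|\le Cs^{\vartheta-1}$. By integration, $v$ is then of class $C^{0,\vartheta}$ up to the boundary near $p$.

If $p\notin S$, Proposition~\ref{p:lipschitz} gives this bound with $\vartheta=1/(k+2)$. By \eqref{e:inverse} it also gives $|\nabla_x\tilde v|\le C$. Letting $s\downarrow0$ we find that $h$ is Lipschitz near $p$, which proves (ii).

If $H\le0$ near $p$, then (iii) follows from Proposition~\ref{p:holder} with $X=0$. If $H\ge0$ near $p$, there are no degenerate sequences by Lemma~\ref{l:blowup}(a). Then $u/r\le Cu_t$ near $F$, and by \eqref{e:scale} we can take $\vartheta=1/(k+2)$.
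\end{proof}

\begin{remark}\label{r:exponent}
Suppose that $h(0)>g(0)$ in Lemma~\ref{l:chart}. Harnack's inequality in small balls centered at $(0,h(0))$ gives $u(0,h(0)+\tau)\le C\tau^{k+2}$. Equivalently, $\tilde v(0,s)-h(0)\ge cs^{1/(k+2)}$. So the exponent in Theorem~\ref{t:main}(ii) cannot be improved at any point where $h\neq g$.
\end{remark}

\section{A discontinuous trace}\label{s:disc}

The example is built from the quartic form
\[
Q(\xi_1,\xi_2):=\xi_1^4-7\xi_1^2\xi_2^2+13\xi_2^4 .
\]
Completing the square in two ways and differentiating, we find
\begin{equation}\label{e:Q}
Q\ge\frac{\xi_1^4}{20},\qquad Q\ge\frac{3\xi_2^4}4,\qquad\Delta Q=-2\xi_1^2+142\xi_2^2 .
\end{equation}
As in the classical nonexistence argument of \cite[Section~14.4]{GT}, we use two barriers in succession.

\begin{proof}[Proof of Theorem~\ref{t:examples}(i)]
\emph{Step 1: the domain and the datum.}
Write $x=(x_1,x')\in\R\times\R^{n-2}$ and $s:=(|x'|^2-1)/2$. Define
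\[
K:=\{(x,z):z+10z^2+Q(x_1,s)\le0\},\qquad\Omega:=B_3\setminus K .
\]
On $K$ we have $-1/10\le z\le0$ and $Q\le1/40$. By \eqref{e:Q} this implies $K\subset B_2$ and $x'\ne0$ on $K$. At a critical point of the defining polynomial with $x'\neq0$ we have $z=-1/20$ and $Q=0$, so the critical value is not zero. Hence $\partial\Omega$ is real analytic. It is also clear that $\Omega$ is connected, since $K$ meets each line parallel to the $z$ axis in an interval. Note that
\begin{equation}\label{e:below}
K\subset\{z\le-x_1^4/20\}.
\end{equation}

Consider the $(n-3)$-dimensional sphere $\Sigma:=\{x_1=s=z=0\}\subset\partial K$. Near $\Sigma$ we have $\Omega=\{z>\varphi(x)\}$, where $\varphi=-Q+O(Q^2)$ is an analytic function of $Q=Q(x_1,s)$. On $\{s=0\}$, \eqref{e:Q} gives $H=2x_1^2+O(x_1^6)$. So every point of $\Sigma$ lies in the closure of the open set $\{H>0\}$, on which $h=g$ by \cite[Theorem~15.9]{Giusti}.

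Fix $p\in\Sigma$ and let $\rho$ denote the distance from $p$ in $\R^n$. Take $g:=1-\rho^2/a^2$, with $a\in(0,1/8)$ to be chosen. At each $q\in\Sigma\cap B_{a/2}(p)$ we then have
\[
\operatorname{ess\,lim\,sup}h\ge g(q)\ge3/4 .
\]
We shall prove that the essential lower limit at $q$ is at most $5/8$.

\smallskip\noindent\emph{Step 2: localization.}
For $\rho>a$ let
\[
\phi(\rho):=a\int_{\rho/a}^\infty\frac{2\tau^2}{\tau^4-1}\,d\tau .
\]
With $\tau=\rho/a$ we have $\rho^{n-1}\phi'/\sqrt{1+\phi'^2}=-2a^{n-1}\tau^{n+1}/(1+\tau^4)$. This has negative derivative because $n\ge3$, so $\MS \phi<0$. Moreover $\phi\to\infty$ as $\rho\downarrow a$, and $g<0<\phi$ for $\rho>a$. By (G3), $t\le \phi$ on $G\cap\{\rho>a\}$. In particular
\begin{equation}\label{e:localized}
t\le2a\qquad\text{on }G\cap\{\rho\ge2a\}.
\end{equation}

\smallskip\noindent\emph{Step 3: the datum is not attained.}
Let
\[
w(x_1,t):=\frac{t^4-7t^2x_1^2}{260}=\frac{Q(t,x_1)}{260}-\frac{x_1^4}{20}\ge-\frac{x_1^4}{20}.
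\]
Since $\Delta w=-(t^2+7x_1^2)/130$, there is $r_0\in(0,1/4)$ such that $\MS w<0$ for $0<|(x_1,t)|\le2r_0$. Choose $a<r_0/2$ so small that $w(x_1,\pm r_0)>2a$ for $|x_1|\le2a$.

By \eqref{e:localized}, the compact set $G':=G\cap\{|t-1/2|\le r_0\}$ lies over $B_{2a}(p)$. We claim that
\begin{equation}\label{e:second}
z\le w(x_1,t-1/2)\qquad\text{on }G'.
\end{equation}
Suppose that the difference of the two sides has a positive maximum on $G'$. By \eqref{e:below} the maximum point does not lie over $\partial\Omega$, and by the choice of $a$ it satisfies $|t-1/2|<r_0$. So at this point the graph of $v$ touches a translate of the graph of $w$ from below, with respect to the $z$ direction. The tangent plane of the graph of $v$ does not contain $e_{n+1}$. Hence $w_t\ne0$ at the touching point, and so $\MS w<0$ there. This contradicts the minimality of the graph of $v$ and proves \eqref{e:second}.

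Let $q\in\Sigma\cap B_{a/2}(p)$. By \eqref{e:second}, $v\ne1/2$ on the segment $\{q+ze_n:0<z\le1\}\subset\Omega$. By \eqref{e:localized}, $v<1/2$ at its upper endpoint. Hence $v<1/2$ on the whole segment, and the fiber of $G$ over $q$ contains $[1/2,3/4]$.

\smallskip\noindent\emph{Step 4: conclusion.}
Apply Lemma~\ref{l:chart} to $-v$ at $q$, and let $y\in F$ be the point with $t=-9/16$. Suppose that $h>5/8$ a.e.\ near $q$. Then $u>0$ a.e.\ near $y$. By \eqref{e:pde}, $\varphi+u$ solves the minimal surface equation in a full neighborhood of $y$, so $Lu_t=0$ there. Since $u_t\ge0$ and $u_t(y)=0$, we get $u_t\equiv0$ near $y$. This contradicts Lemma~\ref{l:chart}(3). Hence $\operatorname{ess\,lim\,inf}h\le5/8$ at $q$.
\end{proof}

\section{Traces with small H\"older exponent}\label{s:holder}

In this section $n=3$, $x\in\R^2$, and $y=(x,t)\in\R^3$. We look for a solution whose blow-up at a free boundary point is independent of $t$ and supported in a thin wedge. We first construct the blow-up.

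\begin{lem}\label{l:model}
For every $\beta_0\in(0,1/8)$ there are an even integer $k\geq 2$, a homogeneous polynomial $P(x)$ of degree $k$ which is positive on $\R^2\setminus\{0\}$, and a nonnegative $U\in C^{1,1}_{\rm loc}(\R^2)$, homogeneous of degree $m:=k+2$, such that
\[
\Delta U=P\id_{\{U>0\}}
\]
and $\{U>0\}$ is a sector of opening $\pi/\gamma$, with $m-\beta_0<\gamma<m$.
\end{lem}

\begin{proof}
Let $\theta_m:=\pi/(2m)$, let $T_k$ be the Chebyshev polynomial of even degree $k$, and set
\[
P(x):=x_1^k\Big(2+T_k\Big(\frac{x_2}{x_1\tan\theta_m}\Big)\Big).
\]
This is a homogeneous polynomial, even in $x_2$. It is positive away from $0$ because $T_k\ge-1$ and the leading coefficient of $T_k$ is positive. Put
\[
\hat P(\theta):=P(\cos\theta,\sin\theta),\qquad J(\theta):=\int_0^\theta\hat P(s)\cos(ms)\,ds .
\]
Since $\hat P\le3$ on $[0,\theta_m]$, we have $0<J(\theta_m)\le3/m$.

Now let $1+\beta_0/(2m)\le\theta/\theta_m\le1+\beta_0/m$. Then $\cos(m\theta)\le-\beta_0/(2m)$. We also have $\tan\theta/\tan\theta_m\ge\theta/\theta_m$ and $T_k(1+s)\ge\frac12(1+\sqrt{2s})^k$ for $s\ge0$. For large $m$ these give $\hat P(\theta)\ge\frac14(1+\sqrt{\beta_0/m})^k$. Hence
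\[
J\big((1+\beta_0/m)\theta_m\big)\le\frac3m-\frac{c\beta_0^2}{m^3}\big(1+\sqrt{\beta_0/m}\big)^{m-2},
\]
which is negative for large $m$. So $J(\theta_0)=0$ for some $\theta_0\in(\theta_m,(1+\beta_0/m)\theta_m)$. The number $\gamma:=\pi/(2\theta_0)$ lies in the required range.

In polar coordinates, let $U:=|x|^m\psi(\theta)$ for $|\theta|\le\theta_0$ and $U:=0$ elsewhere, where
\[
\psi(\theta):=\frac1m\int_{|\theta|}^{\theta_0}\hat P(s)\sin\big(m(s-|\theta|)\big)\,ds .
\]
The function $\psi$ is of class $C^1$ across $0$ because $J(\theta_0)=0$. It solves $\psi''+m^2\psi=\hat P$, and $\psi=\psi'=0$ at $\pm\theta_0$. It is positive for $|\theta|<\theta_0$ because $m\theta_0<\pi$.
\end{proof}

We fix these objects, regard them as functions on $\R^3$, and set $\beta:=m-\gamma$ and $\lambda:=2^\beta$. Let $\|\cdot\|$ be the norm of $L^2(B_1)$. Let $\Psi$ be the positive multiple of $|x|^\gamma\cos(\gamma\theta)\id_{\{U>0\}}$ with $\|\Psi\|=1$. Define
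\[
\mathsf a(w):=\int_{B_1}w\Psi,\qquad\mathsf b(w):=\|w-\mathsf a(w)\Psi\|,\qquad\mathcal Tw(y):=2^mw(y/2).
\]
The next lemma says that $\Psi$ is the only unstable direction at the fixed point $U$ of $\mathcal T$. The compactness argument is of the type used by Weiss \cite{Weiss}; see also \cite{Liu}.

\begin{lem}\label{l:linear}
For every $\eta>0$ there is $\delta\in(0,1)$ with the following property. Let $0<N\le\delta$, and let $u\ge0$ be a $C^1$ weak solution of
\begin{equation}\label{e:perturbed}
\dv(\bar A\nabla u)=f\id_{\{u>0\}}\qquad\text{in }B_1 .
\end{equation}
Assume that $w:=u-U$ satisfies $\|w\|\le N$, and that the error $\|\bar A-I\|_\infty+\|f-P\|_\infty$ is at most $\delta N$. Then
\[
|\mathsf a(\mathcal Tw)-\lambda\mathsf a(w)|\le\eta N,\qquad\mathsf b(\mathcal Tw)\le\tfrac\lambda2\mathsf b(w)+\eta N .
\]
In particular $\|\mathcal Tw\|\le(\lambda+2\eta)N$.
\end{lem}

\begin{proof}
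We have
\[
\dv(\bar A\nabla w)=P\big(\id_{\{u>0\}}-\id_{\{U>0\}}\big)+(f-P)\id_{\{u>0\}}+\dv\big((I-\bar A)\nabla U\big).
\]
The first term on the right is nonnegative where $w>0$ and nonpositive where $w<0$. Hence, for $s<1$, Caccioppoli's inequality and the local maximum principle for $w_\pm$ give
\[
\|w\|_{L^\infty(B_s)}+\|\nabla w\|_{L^2(B_s)}\le C_sN,\qquad\int_{B_s\cap\{U=0\}}P|w|\le C_sN^2 .
\]

Suppose that the lemma fails along a sequence with $\delta_j\to0$. Up to a subsequence, $w_j/N_j$ converges to some $w_\infty$, weakly in $L^2(B_1)$ and in $H^1_{\rm loc}(B_1)$, and strongly in $L^2(B_{1/2})$. By the second estimate, $w_\infty=0$ a.e.\ outside the wedge $\{U>0\}$. By the first, $u_j>0$ on any given compact subset of $B_1\cap\{U>0\}$ for large $j$. So $w_\infty$ is harmonic in $B_1\cap\{U>0\}$.

By separation of variables, $w_\infty$ is an orthogonal sum of homogeneous harmonic functions in the wedge which vanish on its sides. Their degrees are $i\gamma+l$, with integers $i\ge1$ and $l\ge0$. The term of degree $\gamma$ is a multiple of $\Psi$, and all others have degree at least $\gamma+1$. Therefore
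\[
\mathsf a(\mathcal Tw_\infty)=\lambda\mathsf a(w_\infty),\qquad
\mathsf b(\mathcal Tw_\infty)\le\tfrac\lambda2\mathsf b(w_\infty)\le\tfrac\lambda2\liminf_j\mathsf b(w_j/N_j).
\]
Since $\mathcal Tw_j/N_j\to\mathcal Tw_\infty$ strongly in $L^2(B_1)$, this is a contradiction.
\end{proof}

Next we produce a generalized solution which is close to $U$ at unit scale, and which passes from one side of $U$ to the other as $t$ increases.

\begin{prop}\label{p:realization}
There is $C_1$, depending only on $U$ and $P$, such that the following holds for all $s_0\in(0,1/8)$ and $e_0>0$. There are $\varepsilon,\tau_0>0$, a polynomial $g$, and a bounded domain $\Omega\subset\R^3$ with real-analytic boundary, such that $\Omega=\{z>\varphi(x)\}$, $H\le0$ and $g<-\tau_0-3$ near $0\in\partial\Omega$, and such that $G\cap\{|x|<2,\ |t|<\tau_0+3\}$ is a graph $\{z=\varphi(x)+\varepsilon u(x,t)\}$. For $|\tau|\le\tau_0+1$ and $r\le1$, the functions $u_{\tau,r}(y):=r^{-m}u((0,\tau)+ry)$ satisfy:
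\begin{enumerate}
\item[(a)] $|u_{\tau,1}-U|\le C_1s_0$ in $B_1$;
\item[(b)] $\pm(u_{\pm\tau_0,1}-U)\ge s_0U-e_0$ in $B_1$;
\item[(c)] if $\|u_{\tau,r}-U\|\le1$, then $u_{\tau,r}$ solves an equation of the form \eqref{e:perturbed} with error at most $e_0\sqrt r$.
\end{enumerate}
\end{prop}

\begin{proof}
We choose, in this order, $\nu>0$ small, $M\ge1/\nu$ large, $d\in\mathbb N$ large, and $\varepsilon>0$ small. Constants denoted by $C$ depend only on $U$ and $P$.

\smallskip\noindent\emph{Step 1: the domain and the datum.}
Let $\Phi(x)$ be a homogeneous polynomial of degree $m$ with $\Delta\Phi=P$. Put $C_2:=1+\max_{|x|\le4}(U+|\Phi|)$ and $R:=4C_2$. In terms of the coordinate $\zeta:=z/\varepsilon+\Phi(x)$, let
\[
\Omega:=\big\{|x/4|^{2d}+(\zeta/R-1)^2<1\big\}.
\]
The lower half of $\partial\Omega$ is the graph $\zeta=\zeta_0(x):=R(1-\sqrt{1-|x/4|^{2d}})$. Thus $\varphi=\varepsilon(\zeta_0-\Phi)$. We have
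\begin{equation}\label{e:steep}
|\nabla\zeta_0|\ge d\,\zeta_0/4\quad\text{for }|x|<4,\qquad \zeta_0\le\nu/4\quad\text{for }|x|\le3,
\end{equation}
the latter for $d$ large. The function $f:=-H/\varepsilon$ equals $P-\Delta\zeta_0+O(\varepsilon^2|x|^{3m-4})$. So we can arrange that
\begin{equation}\label{e:forcing}
|f-P|\le\tfrac12e_0|x|^{k+1}\qquad\text{for }|x|\le3 .
\end{equation}
In particular $H\le0$ near $0$.

Let $g$ be a polynomial in $(x,\zeta)$ such that
\begin{equation}\label{e:datum}
\Big|g-M\Big(\frac\zeta{U+\nu}-1\Big)\Big|\le1\qquad\text{for }|x|\le4,\ 0\le\zeta\le2R .
\end{equation}
On $\partial\Omega$ the datum is bounded below by the affine function $l:=M(z/(\varepsilon C_2)-2)-1$. Applying (G3) to $-v$, with strictly concave perturbations of $-l$, we get $t\ge l\ge M(\zeta/C_2-3)-1$ on $G$. Hence
\[
\zeta<R\qquad\text{on }G':=G\cap\{|t|\le M/2\},
\]
and $v>M/2$ near the upper half of $\partial\Omega$. By \eqref{e:steep} and \eqref{e:datum}, $g<-M/2$ on the lower half of $\partial\Omega$ for $|x|\le3$.

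\smallskip\noindent\emph{Step 2: barriers.}
Fix $t_0$ with $|t_0|\le M/4$ and put $s:=t_0/M$. We claim that on $G\cap\{t=t_0\}$
\begin{align}
\zeta&\le\mu U+C_2(1+s-\mu)_++C\nu&&\text{for }0\le\mu\le1,\label{e:upper}\\
\zeta&\ge\mu U-C_2(\mu-1-s)_+-C\nu&&\text{for }1\le\mu\le2.\label{e:lower}
\end{align}
Observe that, by \eqref{e:datum},
\begin{equation}\label{e:onboundary}
|\zeta-(1+s)U|\le C\nu\qquad\text{on }\partial G\cap\{|t-t_0|\le\nu M\}.
\end{equation}

Let $U_*\geq 0$ be a mollification of $U$ such that $|U_*-U|\le\nu$, $|\nabla U_*|\le C$ and $0\le\Delta U_*\le P+\nu$ for $|x|\le4$. Consider a maximum point on $G'$ of
\[
\Xi:=\zeta-\mu U_*+\nu|x|^2-\tfrac\nu2(t-t_0)^2 .
\]
To prove \eqref{e:upper} it suffices to show that $\Xi\le C_2(1+s-\mu)_++C\nu$ at this point. If $|t-t_0|\ge\nu M$, then $\Xi\le0$ because $M$ is large. So assume $|t-t_0|<\nu M$. If the point belongs to $\partial G$, we use \eqref{e:onboundary}. Otherwise $G$ is tangent there to a level set of $\Xi$. This level set is a graph $z=\varepsilon\phi(x,t)$, with $\phi$ independent of $\varepsilon$ up to an additive constant and $\Delta\phi\le-2\nu$. For small $\varepsilon$ we therefore have $\MS(\varepsilon\phi)<0$, and the point cannot lie on the graph of $v$. So it lies over the lower half of $\partial\Omega$, and (G1) gives $|\nabla\zeta_0|\le C$. By \eqref{e:steep}, $\zeta=\zeta_0\le C/d\le\nu$. Thus $\Xi\le C\nu$, and \eqref{e:upper} is proved.

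For \eqref{e:lower}, consider a minimum point on $G'$ of
\[
\zeta-\mu U-\nu|x|^2+\tfrac\nu2(t-t_0)^2 .
\]
The required lower bound is clear if $|t-t_0|\ge\nu M$, if the point belongs to $\partial G$, or if $U=0$ there. In the remaining case $U$ is smooth near the point, and $G$ touches from above a graph $z=\varepsilon\phi(x,t)$ with $\Delta\phi\ge3\nu$. Since $U\in C^{1,1}$, we have $\MS(\varepsilon\phi)>0$ for small $\varepsilon$. On the other hand, $G$ is locally a graph over $(x,t)$, and it is a weak supersolution by (G2). This contradicts the strong maximum principle.

Taking $\mu=1$ and $\mu=1+s$ in \eqref{e:upper} and \eqref{e:lower}, we obtain on $G\cap\{t=t_0\}$
\begin{equation}\label{e:trap}
|\zeta-U|\le C_2|s|+C\nu,\qquad\operatorname{sgn}(s)\,(\zeta-U)\ge|s|U-C\nu .
\end{equation}

\smallskip\noindent\emph{Step 3: $G$ is a graph.}
By Step 1, in the region $\{|x|<3,\ |t|<M/2\}$ the hypersurface $G$ is the boundary of
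\[
E:=\{z\le\varphi(x)\}\cup\{(x,z,t):(x,z)\in\Omega,\ v(x,z)<t\}.
\]
The set $E$ minimizes perimeter between two obstacles, namely the lower and upper halves of $\partial\Omega\times\R$. In this region they are graphs whose $C^2$ norms are $O(\varepsilon)$. So $E$ is an almost minimizer of perimeter, with constants independent of $\varepsilon$, and it converges to $\{z<0\}$ as $\varepsilon\to0$. By the regularity theorem for almost minimizers which are close to a half-space, cf.~\cite[Chapter~26]{Maggi}, for small $\varepsilon$ the set $G\cap\{|x|<5/2,\ |t|<M/3\}$ is a graph over $(x,t)$ with $C^{1,1/4}$ norm bounded independently of $\varepsilon$.

Write this graph as $z=\varphi+\varepsilon u$, so that $u=\zeta-\zeta_0\in[0,R]$. Set $\tau_0:=s_0M$ and $C_1:=2C_2$. For $\nu$ small, (a) and (b) follow from \eqref{e:trap} and \eqref{e:steep}.

\smallskip\noindent\emph{Step 4: the equation.}
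As in Section~\ref{s:obstacle}, $u$ solves $\dv(\bar A\nabla u)=f\id_{\{u>0\}}$, with $\bar A=\int_0^1D\mathbf n(\nabla\varphi+s\varepsilon\nabla u)\,ds$. Let $C'$ denote constants independent of $\varepsilon$. The Schauder estimates give $\|u\|_{C^{1,1/4}}\le C'$ on $\{|x|<2,\ |t|<\tau_0+3\}$. Moreover $|\bar A-I|\le C'\varepsilon^2(|x|^2+|\nabla u|^2)$.

If $\|u_{\tau,r}-U\|\le1$, then $u\le Cr^m$ at some point of $B_r(0,\tau)$. Since $u\ge0$ in $B_{2r}(0,\tau)$, the $C^{1,1/4}$ bound gives $|\nabla u|\le C'r^{1/4}$ at that point, and hence in all of $B_r(0,\tau)$. So $|\bar A-I|\le C'\varepsilon^2\sqrt r$ there. Together with \eqref{e:forcing}, this proves (c) for small $\varepsilon$.
\end{proof}

It remains to select the height at which the unstable direction is not excited. We do this by a shooting argument of Wa\.zewski type.

\begin{proof}[Proof of Theorem~\ref{t:examples}(ii)]
Apply Lemma~\ref{l:model} with $\beta_0=\vartheta/8$, so that $8\beta<\vartheta$.

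\smallskip\noindent\emph{Step 1: choice of constants.}
Put $c_1:=\mathsf a(U)/2>0$, and fix $K\ge1$ with $Kc_1\ge C_1|B_1|^{1/2}$. Choose $\eta>0$ so that
\[
\tfrac\lambda2+2\eta\le2^{-1/2},\qquad\lambda-2K\eta\ge1,\qquad\lambda+2\eta\le\lambda^2,
\]
and let $\delta$ be given by Lemma~\ref{l:linear}. Choose $s_0\in(0,1/8)$ with $2Kc_1s_0\le\delta$, and set $\sigma_j:=c_1s_02^{-j/2}$. Apply Proposition~\ref{p:realization} with a small $e_0\le\delta\sigma_0$, and write
\[
w_j^\tau:=u_{\tau,2^{-j}}-U,\qquad\text{so that}\quad w_{j+1}^\tau=\mathcal Tw_j^\tau .
\]
By (a) we have $\|w_0^\tau\|\le K\sigma_0$. By (b) we have $\pm\mathsf a(w_0^{\pm\tau_0})\ge\sigma_0$ if $e_0$ is small enough. By (c), Lemma~\ref{l:linear} applies to $w_j^\tau$ with any $N$ such that $\max\{\|w_j^\tau\|,\sigma_j\}\le N\le\delta$.

\smallskip\noindent\emph{Step 2: shooting.}
We construct nested compact intervals $I_j\subset[-\tau_0,\tau_0]$ such that
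\[
|\mathsf a(w_j^\tau)|\le\sigma_j,\qquad\mathsf b(w_j^\tau)\le K\sigma_j\qquad\text{for }\tau\in I_j,
\]
and such that $\mathsf a(w_j^\tau)$ equals $-\sigma_j$ at the left endpoint of $I_j$ and $\sigma_j$ at the right one. The interval $I_0$ exists by continuity in $\tau$. Given $I_j$, apply Lemma~\ref{l:linear} with $N=2K\sigma_j$. It gives $\mathsf b(w_{j+1}^\tau)\le K\sigma_{j+1}$ on $I_j$. It also shows that $\mathsf a(w_{j+1}^\tau)$ is at most $-\sigma_j$ at the left endpoint and at least $\sigma_j$ at the right one. So $I_{j+1}$ exists by continuity.

Let $\tau_*\in\bigcap_jI_j$. Then $\|w_j^{\tau_*}\|\le2K\sigma_j$ for all $j$. In particular $u(0,\tau_*)=0$, and so $h(0)\ge\tau_*$ by Lemma~\ref{l:chart}.

\smallskip\noindent\emph{Step 3: the trace.}
For large $i$ let $\tau_i':=\tau_*-2^{-i}$. We have $B_{2^{-i}}(0,\tau_i')\subset B_{2^{1-i}}(0,\tau_*)$, and $U$ does not depend on $t$. Hence $\|w_i^{\tau_i'}\|\le C\sigma_i$, with $C\ge1$ independent of $i$.

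Let $l_i:=\lfloor i/(8\beta)\rfloor$. Since $\lambda^{2l_i}\le2^{i/4}$, we have $C\sigma_i\lambda^{2l_i}\to0$. For large $i$ we can therefore apply Lemma~\ref{l:linear} successively with $N=C\sigma_i\lambda^{2l}$, for $l=0,\dots,l_i-1$. This gives
\[
\|w_{i+l_i}^{\tau_i'}\|\le C\sigma_i\lambda^{2l_i}<\|U\| .
\]
So $u$ is positive at some point $(x_i,t_i)$ of the ball with center $(0,\tau_i')$ and radius $2^{-i-l_i}$. By Lemma~\ref{l:chart}(4), $h(x_i)<t_i$. We conclude that
\[
h(0)-h(x_i)\ge2^{-i-1},\qquad|x_i|\le2^{-i/(8\beta)} .
\]
The function $h$ is continuous near $0$ by Theorem~\ref{t:main}(iii). Since $\vartheta>8\beta$, it is not of class $C^{0,\vartheta}$ in any neighborhood of $0$.
\end{proof}

\end{document}
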